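\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{\mathfrak e}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\bE}{\mathbf E}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Schr\"odinger kink dynamics]{Kink dynamics for Schr\"odinger equations with competing nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One-dimensional Schr\"odinger equations with competing nonlinearities, such as the cubic--quintic equation and the quantum droplet model, have a kink joining the vacuum to a liquid of constant density. Holmer, Kevrekidis and Pelinovsky proved its orbital stability for a class of double powers. We prove its asymptotic stability under all small perturbations in the energy space, for general nonlinearities with two nondegenerate wells and with no spectral assumption. The phase of the kink converges. Its position obeys an explicit acoustic law and can be unbounded. The proof combines a virial estimate on each side of the kink with a positivity property of the factorized linear problem.
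\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
A medium that is attractive at low density and repulsive at high density can behave like a liquid: there is a preferred density at which it coexists with the vacuum. This occurs in Bose mixtures and in nonlinear optics \cite{PA,Mis}. In one space dimension the standard model is
\begin{equation}\label{NLS}
i\pt\psi+\px^2\psi=f(|\psi|^2)\psi,\qquad (t,x)\in\R\times\R,
\end{equation}
with conserved energy
\[
E[\psi]=\int\big(|\px\psi|^2+F(|\psi|^2)\big)dx,\qquad F(\rho)=\int_0^\rho f .
\]
Throughout the paper $f\in C([0,\infty))\cap C^2((0,\infty))$ is real-valued and satisfies
\begin{enumerate}
\item[(H1)] $F>0$ on $(0,1)$, and $F(1)=f(1)=0$;
\item[(H2)] $f(0)=m^2$ and $2f'(1)=c^2$, with $m,c>0$;
\item[(H3)] $\rho|f'(\rho)|+\rho^2|f''(\rho)|\le C\rho^{\alpha/2}$ on $(0,1)$, for some $\alpha\in(0,1]$.
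\end{enumerate}
The first two conditions say that $\psi=0$ and $|\psi|=1$ are consecutive nondegenerate wells of equal depth. The number $c$ is the speed of sound in the liquid. The third condition is a H\"older regularity assumption at the vacuum.

After scaling and a choice of frequency, every equation with a focusing term $|\psi|^p\psi$ and a defocusing term $|\psi|^q\psi$, $0<p<q$, has this form, with
\begin{equation}\label{powers}
F(\rho)=\rho\Big(1-\frac q{q-p}\rho^{p/2}+\frac p{q-p}\rho^{q/2}\Big).
\end{equation}
The case $(p,q)=(2,4)$ is the cubic--quintic equation. The case $(p,q)=(1,2)$ is the quantum droplet equation of Petrov and Astrakharchik \cite{PA}.

\subsection{Kinks}
Up to translation, there is a unique function $H:\R\to(0,1)$ such that
\begin{equation}\label{kink}
H'=\sqrt{F(H^2)},\qquad H(-\infty)=0,\qquad H(+\infty)=1 .
\end{equation}
It satisfies $H''=f(H^2)H$, so it is a stationary solution of \eqref{NLS}. This is the \emph{kink}, also called the half-kink. In the cubic--quintic case $H^2=\frac12(1+\tanh x)$, but in general there is no formula. The natural energy space is
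\[
\bE=\big\{\psi\in H^1_{\rm loc}(\R;\C):\ \px\psi\in L^2(\R),\ |\psi|-H\in L^2(\R)\big\},
\]
and we measure the distance to the kink by
\begin{equation}\label{dist}
d(\psi)^2=\|\px\psi-H'\|_{L^2(\R)}^2+\|\psi-H\|_{L^2(\R_-)}^2+\big\||\psi|-H\big\|_{L^2(\R_+)}^2 .
\end{equation}
Notice that $d(\psi)\le\|\psi-H\|_{H^1}$, and that the phase of an element of $\bE$ need not have a limit at $+\infty$. The Cauchy problem in $\bE$ is recalled in Subsection \ref{ss:cauchy}.

\subsection{Main results}
Our first result is the asymptotic stability of the kink.

\begin{theorem}\label{th:main}
Assume \textup{(H1)--(H3)}. There exist $\delta_0,C>0$ with the following property. Let $\psi_0\in\bE$ satisfy $\delta:=d(\psi_0)\le\delta_0$. Then the solution of \eqref{NLS} with $\psi(0)=\psi_0$ is global, and there are $\theta_+\in\R$ and $y\in C^1([0,\infty))$ such that
\begin{equation}\label{main:bound}
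|\theta_+|+|y(0)|+\|\dot y\|_{L^2(0,\infty)}+\sup_{t\ge0}d\big(e^{-i\theta_+}\psi(t,\cdot+y(t))\big)\le C\delta .
\end{equation}
Moreover $\dot y(t)\to0$, and for every bounded interval $I$,
\begin{equation}\label{main:AS}
\lim_{t\to+\infty}\big\|\psi(t,\cdot+y(t))-e^{i\theta_+}H\big\|_{L^\infty(I)}=0 .
\end{equation}
Finally, if $0<\nu<c$ and $\delta$ is small enough depending on $\nu$, then
\begin{equation}\label{main:cone}
\lim_{t\to+\infty}\ \sup_{0\le x\le\nu t}\big||\psi(t,x+y(t))|-H(x)\big|=0 .
\end{equation}
\end{theorem}

The theorem applies to all the nonlinearities \eqref{powers}, and it extends to moving kinks by Galilean invariance. The proof also shows that the local $H^1$ norm of the modulated perturbation is square integrable in time, see \eqref{ILED}. We do not claim that this norm tends to zero along every sequence of times. Convergence for the global distance $d$ is excluded by energy conservation unless $E[\psi_0]=E[H]$.

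The closest earlier result is due to Holmer, Kevrekidis and Pelinovsky \cite{HKP}. They proved that the kink is orbitally stable, modulo phase and translation, for the cubic--quintic equation and for competing powers at or above the cubic one. See also \cite{KP} on the persistence of these kinks, and \cite{Kat,Mis} for numerical and spectral studies. Le Coz, Li and Tsai \cite{LLT,LT} constructed special solutions made of half-kinks and fast solitons. To our knowledge, asymptotic stability of \eqref{kink} was not known for any nonlinearity.

The phase in \eqref{main:AS} is constant, but the translation cannot be taken constant. Our second result computes it from the initial data.

\begin{theorem}\label{th:drift}
In the setting of Theorem \ref{th:main}, for all $t\ge1$,
\begin{equation}\label{drift}
\bigg|\,y(t)-\int_0^{ct}\Big(H^2-|\psi_0|^2+\frac2c\im(\overline{\psi_0}\,\px\psi_0)\Big)dx\,\bigg|\le C\delta\,t^{1/3}.
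\end{equation}
In particular, if $\frac13<\gamma<\frac12$ and $\psi_0=H+\eps(1+x^2)^{(\gamma-1)/2}$ with $\eps\in\R$ small, then
\[
y(t)=-\frac{2\eps}\gamma(ct)^\gamma+O(|\eps|t^{1/3}).
\]
\end{theorem}

The integral in \eqref{drift} is the displacement that linear acoustics predicts for a free surface hit by a sound wave. Since $\dot y\in L^2$, one always has $y(t)=o(t^{1/2})$. Theorem \ref{th:drift} shows that the exponent $\frac12$ is optimal, even for perturbations in $H^1(\R)$.

\subsection{Main difficulties}
Writing $\psi=H+u_1+iu_2$ and linearizing, one finds $\pt u_1=L_-u_2$, $\pt u_2=-L_+u_1$, where
\begin{equation}\label{L}
L_\pm=-\px^2+V_\pm,\qquad V_-=f(H^2),\qquad V_+=f(H^2)+2H^2f'(H^2).
\end{equation}
The symmetries give $L_-H=0$ and $L_+H'=0$. We follow the virial approach of Kowalczyk, Martel and Mu\~noz \cite{KMM1,KMM2}, which Martel adapted to Schr\"odinger solitons \cite{Martel}. Three features of the kink require further arguments.

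\medskip
\emph{Two different states at infinity.} On the left the vacuum may be focusing. For \eqref{powers} with $p<4$ it carries solitons of arbitrarily small $H^1$ norm, so small perturbations need not scatter. We use there the exponential weights of \cite{KMM2}. On the right, $\psi-H$ is in general neither small nor square integrable. We use there the momentum in polar variables, as in \cite{BGS,HM}. The polar identity contains a gradient term with the wrong sign, but its coefficient is small where $H$ is close to $1$. We therefore join the two virial functionals well inside the liquid.

\medskip
\emph{No spectral gap.} Sound waves have all frequencies. The threshold at zero carries both the eigenfunction $H'$ and the bounded resonance $iH$, and the vacuum creates two further thresholds at $\pm m^2$. The virial estimate leaves a localized $L^2$ term. Following an idea of Cuccagna, Maeda and their collaborators \cite{CM,BCDM}, we control this term by a linear estimate instead of a second virial functional. Those works use Kato smoothing. We use a weaker inequality on a bounded interval, Lemma \ref{lem:compact}, which follows by compactness and requires no expansion of the resolvent at the thresholds.

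\medskip
\emph{An arbitrary nonlinearity.} The linear inequality requires the absence of embedded eigenvalues and of resonances other than the symmetry modes. The potentials $V_\pm$ may have any number of wells, so we cannot rely on repulsivity. Instead, we factorize $L_-$ and $L_+$ by means of the positive functions $H$ and $H'$. The eigenvalue problem becomes a cyclic first order system whose coefficients have one sign. A solution that decays in the liquid then keeps its sign on the whole line, which is incompatible with its behavior in the vacuum. Propagation of signs of this kind is classical for fourth order equations \cite{LN}.

\subsection{Related literature}
For the Gross--Pitaevskii equation, which has the same density at both ends, asymptotic stability was proved by B\'ethuel, Gravejat and Smets for dark solitons \cite{BGS} and by Gravejat and Smets for the black soliton \cite{GS}. Holmer and Malik \cite{HM} gave a direct virial proof for dark solitons, and Berthoumieu \cite{Ber} treated general defocusing nonlinearities at speeds close to that of sound. For solitons of the cubic--quintic equation vanishing at both ends we refer to \cite{Martel}. Kinks of real scalar fields are studied by virial methods in \cite{KMM1,KMMV}, and a fourth order model without spectral gap in \cite{MaMu}. Martel and Merle \cite{MaMe} showed, for the KdV equation, that the translation shift of a soliton need not converge under finite energy perturbations.

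\subsection*{Organization of this paper}
Section \ref{s:prelim} contains basic estimates and the coercivity of the energy. The virial estimate is proved in Section \ref{s:virial}, and the linear estimate that complements it in Section \ref{s:transformed}. Theorems \ref{th:main} and \ref{th:drift} are proved in Sections \ref{s:main} and \ref{s:drift}. Section \ref{s:spectral} establishes the spectral property used in Section \ref{s:transformed}.

\section{Preliminaries}\label{s:prelim}

\emph{Notation.} We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $f$ and on the fixed cutoff functions below. For $u\in\C$ we write $u=u_1+iu_2$, and $z\cdot u=\re(\bar zu)$. We set
\[
W(z)=F(|z|^2),\qquad N(z)=f(|z|^2)z=\tfrac12\nabla W(z),\qquad \Pi(\rho)=\rho f(\rho)-F(\rho).
\]
We fix a nonzero function $\xi\in C_c^\infty((-1,0))$ with $\xi\ge0$. We also fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $|\chi'|\lesssim\chi^{1/2}$.

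\medskip
By \eqref{kink}, $H'=mH(1+O(H^\alpha))$ at $-\infty$ and $H'=c(1-H)(1+O(1-H))$ at $+\infty$. Hence $H$ and $H'$ are comparable to $e^{mx}$ on $\R_-$, while $1-H$ and $H'$ are comparable to $e^{-cx}$ on $\R_+$. With $\kappa=\frac12\min\{\alpha m,c\}$ we obtain
\begin{equation}\label{tails}
\begin{gathered}
|H''|\lesssim H'\le H^{\alpha-1}H'\lesssim e^{-2\kappa|x|}\quad\text{on }\R,\\
H^\alpha\lesssim e^{-2\kappa|x|}\quad\text{for }x\le1,\qquad 1-H\lesssim e^{-2\kappa x}\quad\text{for }x\ge0 .
\end{gathered}
\end{equation}

Moving the point $x=0$ at which \eqref{dist} is split changes $d$ by a bounded factor. Shifting the interval of integration in \eqref{drift} by a fixed amount changes the integral by $O(\delta)$. We may therefore choose the translate of the kink, and we require
\begin{equation}\label{normal}
H(-2)=1-\eps_0,\qquad \tfrac c2(1-H)\le H'\le2c(1-H)\quad\text{on }[-2,\infty).
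\end{equation}
The small number $\eps_0\in(0,\frac12)$ depends only on $f$. It is fixed in Lemma \ref{lem:right}.

\begin{lemma}\label{lem:nonlin}
For $u\in\C$ with $|u|\le3$, set
\begin{gather*}
M(u)=N(H+u)-N(H),\qquad R(u)=M(u)-V_+u_1-iV_-u_2,\\
P(u)=W(H+u)-W(H)-2N(H)u_1 .
\end{gather*}
Then
\begin{gather}
|R(u)|\lesssim\min\{|u|^{1+\alpha},H^{\alpha-1}|u|^2\},\qquad
|P(u)-V_+u_1^2-V_-u_2^2|\lesssim|u|^{2+\alpha},\label{R}\\
|M(u)\cdot u-P(u)|\lesssim(H^\alpha+|u|^\alpha)|u|^2 .\label{MP}
\end{gather}
\end{lemma}

\begin{proof}
By (H3), $|DN(z)-m^2\,{\rm Id}|\lesssim|z|^\alpha$ and $|D^2N(z)|\lesssim|z|^{\alpha-1}$ for $0<|z|\le4$. In particular $DN$ is $\alpha$-H\"older continuous on this disc. We have $DN(H)u=V_+u_1+iV_-u_2$ and
\[
M(u)=\int_0^1DN(H+su)u\,ds,\qquad P(u)=2\int_0^1(1-s)\,DN(H+su)u\cdot u\,ds .
\]
This gives all the bounds except $|R(u)|\lesssim H^{\alpha-1}|u|^2$. That one follows from the bound on $D^2N$ if $|u|\le H/2$, and from $|R(u)|\lesssim|u|^{1+\alpha}$ otherwise.
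\end{proof}

\begin{lemma}\label{lem:polar}
Let $\Psi=H+u\in\bE$ with $d=d(\Psi)$ small. Then $|u|\le3$ on $\R$, and on $[-2,\infty)$ one can write $\Psi=(H+a)e^{ib}$ with $a,b$ real. Setting $v=b'$, we have
\begin{gather}
\|u\|_{H^1(-\infty,2)}+\|a\|_{H^1(-2,\infty)}+\|v\|_{L^2(-2,\infty)}\lesssim d,\qquad |u(x)|\lesssim d\,(1+|x|)^{1/2},\label{polar1}\\
d\lesssim\|u\|_{H^1(\R_-)}+\|a\|_{H^1(\R_+)}+\|v\|_{L^2(\R_+)},\label{polar2}\\
|a|\le|u|,\qquad |u'|\lesssim|a'|+|v|+H'|u|\qquad\text{on }[-2,\infty).\label{polar3}
\end{gather}
\end{lemma}

\begin{proof}
The bounds on $u$ in \eqref{polar1} follow from $\|u'\|_{L^2}+\|u\|_{L^2(\R_-)}\lesssim d$. On $(-2,\infty)$ the function $a=|\Psi|-H$ satisfies $|a|\le|u|$, $\|a\|_{L^2}\lesssim d$ and $\|a'\|_{L^2}\lesssim1$. Thus $\|a\|_{L^\infty}\lesssim d^{1/2}$, so $|u|\le3$ and $\Psi$ has a lifting with $|b(0)|\lesssim|u(0)|$. Differentiating,
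\[
e^{-ib}u'=a'+i(H+a)v+(1-e^{-ib})H' .
\]
Since $H|1-e^{ib}|\le2|u|$, this gives \eqref{polar3} and the rest of \eqref{polar1}. For $x\ge0$ we also have $|1-e^{ib}|\le|b(0)|+x^{1/2}\|v\|_{L^2(\R_+)}$, which gives \eqref{polar2}.
\end{proof}

\subsection{Expansion of the energy}
The next lemma plays the role of the coercivity estimates of \cite{HKP}. We include a proof valid under (H1)--(H3).

\begin{lemma}\label{lem:energy}
Let $\Psi=H+u\in\bE$ with $d=d(\Psi)$ small. Then $|E[\Psi]-E[H]|\lesssim d^2$. If moreover $\int u\xi=0$, then $d^2\lesssim E[\Psi]-E[H]$.
\end{lemma}

\begin{proof}
The difference of the energy densities of $\Psi$ and $H$ equals
\[
2(H'u_1)'+|u'|^2+P(u)\ \text{ on }\R_-,\qquad 2(H'a)'+(a')^2+P(a)+(H+a)^2v^2\ \text{ on }\R_+ .
\]
Let $h=H'/H$. Since $a(0)=u_1(0)+u_2(0)^2/(2H(0))+O(d^3)$, the two exact derivatives contribute $-h(0)u_2(0)^2+O(d^3)$. Since $h'+h^2=V_-$,
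\[
\int_{\R_-}\big((u_2')^2+V_-u_2^2\big)-h(0)u_2(0)^2=\int_{\R_-}(u_2'-hu_2)^2 .
\]
Define $g\in H^1(\R)$ by $g=u_1$ on $\R_-$ and $g=a+(u_1(0)-a(0))e^{-x}$ on $\R_+$. By \eqref{R},
\[
E[\Psi]-E[H]=\langle L_+g,g\rangle+\int_{\R_-}(u_2'-hu_2)^2+\int_{\R_+}H^2v^2+O(d^{2+\alpha}).
\]
The first assertion follows.

Assume now that $\int u\xi=0$. The essential spectrum of $L_+$ starts at $\min\{m^2,c^2\}>0$, and $H'>0$ is in its kernel. Hence $0$ is its lowest eigenvalue, and it is simple and isolated. As $\int g\xi=0$ and $\int H'\xi>0$, we get $\|g\|_{H^1}^2\lesssim\langle L_+g,g\rangle$. Next, $u_2$ vanishes at some $x_0\in(-1,0)$, so
\[
u_2(x)=\int_{x_0}^x\frac{H(x)}{H(s)}\,(u_2'-hu_2)(s)\,ds .
\]
For $x\le0$ the kernel is $O(e^{-m|x-s|})$. Young's inequality gives $\|u_2\|_{H^1(\R_-)}\lesssim\|u_2'-hu_2\|_{L^2(\R_-)}$, and we conclude by \eqref{polar2}.
\end{proof}

\subsection{The Cauchy problem}\label{ss:cauchy}
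We recall the standard theory; see \cite{Kato,Zhi}. Let $\psi_0\in\bE$. Then $\psi_0$ is bounded, $\psi_0+H^1\subset\bE$, and $e^{it\px^2}\psi_0-\psi_0\in C(\R;H^1)$ because $\px\psi_0\in L^2$. The map $w\mapsto N(\psi_0+w)$ is continuous on $H^1$ and Lipschitz for the $L^2$ norm on bounded subsets of $H^1$. It satisfies
\[
\|N(\psi_0+w)\|_{H^1}\le C(\psi_0,\|w\|_{L^\infty})\,(1+\|w\|_{H^1}).
\]
A contraction argument for Duhamel's formula gives a unique maximal solution $\psi\in\psi_0+C(J;H^1)$, which can be continued as long as it is bounded in $L^\infty$. The energy is conserved. The usual computation is legitimate because $N(\psi)\in C(J;H^1)$ and $\pt\psi\in C(J;H^{-1})$.

We shall use the following identity, obtained by mollifying in $x$ and integrating by parts. If $z\in C(J;H^1_{\rm loc})$ solves $\pt z=i\px^2z+S$ with $S\in C(J;L^2_{\rm loc})$, then for real $\varphi\in C_c^\infty(\R)$,
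\begin{equation}\label{virid}
\frac d{dt}\int\varphi\im(\bar z\,\px z)=2\int\varphi'|\px z|^2-\frac12\int\varphi'''|z|^2+\im\int\bar S\,(2\varphi\,\px z+\varphi'z).
\end{equation}

\section{Virial estimates at large scale}\label{s:virial}

From now on $\psi$ is the solution with initial data $\psi_0$, and $\delta=d(\psi_0)$ is small.

\subsection{Decomposition of the solution}

\begin{lemma}\label{lem:mod}
The solution is global. There are $C^1$ functions $\theta,y$ with $|\theta(0)|+|y(0)|\lesssim\delta$ such that
\[
\Psi(t,x):=e^{-i\theta(t)}\psi(t,x+y(t))=H(x)+u(t,x)
\]
satisfies, for all $t$,
\begin{equation}\label{orb}
\int u\,\xi=0,\qquad d(\Psi)\lesssim\delta,\qquad |\dot y|+|\dot\theta|\lesssim\|u\|_{L^2(-1,0)} .
\end{equation}
Moreover, with $G=G_1+iG_2:=\dot y\,\px u-i\dot\theta u-iR(u)$,
\begin{equation}\label{system}
\begin{cases}
\pt u_1=L_-u_2+\dot yH'+G_1,\\
\pt u_2=-L_+u_1-\dot\theta H+G_2 .
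\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
The orthogonality condition reads $e^{-i\theta}\int\psi(t,x)\xi(x-y)dx=\int H\xi$. The left side is $C^1$ in $(t,\theta,y)$. Its derivatives in $\theta$ and $y$ are $-i\int\Psi\xi$ and $-\int\Psi\xi'$. When $d(\Psi)$ is small, these are close to $-i\int H\xi$ and $\int H'\xi$, so they are independent over $\R$. The implicit function theorem gives $\theta(0),y(0)=O(\delta)$, and then $d(\Psi(0))\lesssim\delta$. It also gives a $C^1$ continuation of the parameters while $d(\Psi)$ remains small. On such an interval,
\begin{equation}\label{Psi}
\pt\Psi=i\px^2\Psi-iN(\Psi)+\dot y\,\px\Psi-i\dot\theta\Psi,
\end{equation}
which is \eqref{system}. Testing \eqref{system} against $\xi$ gives the bound on $\dot y$ and $\dot\theta$. Lemma \ref{lem:energy} gives $d(\Psi(t))^2\lesssim E[\psi_0]-E[H]\lesssim\delta^2$. Since this bound controls $\|\psi(t)\|_{L^\infty}$, a continuity argument completes the proof.
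\end{proof}

Set $\rho=|\Psi|^2$, $j=\im(\bar\Psi\px\Psi)$ and $\eta=\rho-H^2$. From \eqref{Psi} and \eqref{virid}, in the sense of distributions,
\begin{equation}\label{laws}
\pt\rho+\px(2j-\dot y\rho)=0,\qquad
\pt j+\px\Big(2|\px\Psi|^2+\Pi(\rho)-\frac12\px^2\rho-\dot yj\Big)=0 .
\end{equation}
On $[-2,\infty)$ we also use the variables $a,b,v$ of Lemma \ref{lem:polar}, together with
\[
r=H+a,\qquad \ed=(\px a)^2+a^2+v^2 .
\]

\subsection{The virial functional}
For $A\ge\max\{4,8/\kappa\}$ let
\[
\varphi_+(x)=\int_{-\infty}^xe^{-2s/A}\chi(-s)\,ds,\qquad \varphi_-(x)=-\varphi_+(-x).
\]
These functions are nondecreasing and supported in $[-1,\infty)$ and $(-\infty,1]$, respectively. They satisfy $|\varphi_\pm|\lesssim\min\{A,1+|x|\}$. Define
\[
\cI=\cI_-+\cI_+,\qquad \cI_-=\int\varphi_-\im(\bar u\,\px u),\qquad \cI_+=\int\varphi_+\,\eta v,
\]
and
\[
\cD=\int_\R e^{-4|x|/A}|\px u|^2+\int_{\R_+}e^{-2x/A}\,\ed,\qquad \ell^2=\int_\R e^{-\kappa|x|}|u|^2 .
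\]
In this section the implicit constants are independent of $A$ and $\delta$.

\begin{proposition}\label{prop:virial}
There exist $C_1,K,A_0\ge1$ such that, if $A\ge A_0$ and $\delta$ is small enough depending on $A$, then for all $t\ge0$,
\begin{equation}\label{virial}
|\cI|\le C_1A\delta^2,\qquad \frac d{dt}\cI\ge\frac1{C_1}\cD-C_1\int_{-K}^K|u|^2 .
\end{equation}
\end{proposition}

We treat the two sides of the kink separately.

\subsection{The vacuum side}

\begin{lemma}\label{lem:left}
If $A^2\delta^\alpha$ is small enough, then
\[
\frac d{dt}\cI_-\ge\frac1C\int_{\R_-}e^{4x/A}|\px u|^2-C\ell^2 .
\]
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_-$. We apply \eqref{virid} to $u$, with
\[
S=-iM(u)+\dot y(H'+\px u)-i\dot\theta(H+u).
\]
A truncation of $\varphi$ justifies this, since $u\in H^1(-\infty,2)$ and $S\in L^2(-\infty,2)$. Using the identity $\px[P(u)]=2M(u)\cdot\px u+2H'\re R(u)$, we find
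\begin{equation}\label{left1}
\begin{aligned}
\frac d{dt}\cI_-={}&2\int\varphi'|\px u|^2-\frac12\int\varphi'''|u|^2\\
&+\int\varphi'\big(M(u)\cdot u-P(u)\big)-\dot y\int\varphi'\im(\bar u\,\px u)\\
&-2\int\varphi H'\re R(u)-\dot y\int(2\varphi H''+\varphi'H')u_2-\dot\theta\int(2\varphi H'+\varphi'H)u_1 .
\end{aligned}
\end{equation}
The last line is $O(\ell^2)$ by \eqref{tails}, \eqref{R}, \eqref{orb} and $|\varphi|\lesssim1+|x|$.

On $\R_-$ put $w=e^{x/A}u$, and let $Y=\int_{\R_-}|\px w|^2$. By \eqref{orb}, each of $w_1,w_2$ vanishes somewhere in $(-1,0)$. Hence
\begin{equation}\label{wpoint}
|w(x)|^2\le(1+|x|)\,Y,\qquad x\le0 .
\end{equation}
On $\R_-$ we have $\varphi'=e^{2x/A}$ and $e^{x/A}\px u=\px w-w/A$. Therefore
\[
\int_{\R_-}\Big(2\varphi'|\px u|^2-\frac12\varphi'''|u|^2\Big)=2Y-\frac2A|w(0)|^2\ge\frac32Y .
\]
The contribution of $(0,1)$ to the first two lines of \eqref{left1} is at least $-C\ell^2$. The remaining transport term satisfies
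\[
\Big|\dot y\int_{\R_-}\varphi'\im(\bar u\,\px u)\Big|=\Big|\dot y\int_{\R_-}\im(\bar w\,\px w)\Big|\lesssim\delta\,\ell\,Y^{1/2}.
\]
By \eqref{MP} and \eqref{tails}, the remaining nonlinear term is $O(\ell^2+Y_1)$, where
\[
Y_1=\int_{\R_-}e^{2x/A}|u|^{2+\alpha}=\int_{\R_-}e^{-\alpha x/A}|w|^{2+\alpha}.
\]
We estimate $Y_1$ by the integration by parts of \cite{KMM2}. The boundary term at $0$ is nonpositive and the one at $-\infty$ vanishes. Since $e^{-\alpha x/A}|w|^\alpha=|u|^\alpha\lesssim\delta^\alpha$ on $\R_-$,
\[
Y_1\le\frac{(2+\alpha)A}\alpha\int_{\R_-}e^{-\alpha x/A}|w|^{1+\alpha}|\px w|\lesssim A\,Y_1^{1/2}(\delta^\alpha Y)^{1/2}.
\]
Thus $Y_1\lesssim A^2\delta^\alpha Y$, and altogether $\frac d{dt}\cI_-\ge Y-C\ell^2$. Finally, \eqref{wpoint} gives
\[
\int_{\R_-}e^{4x/A}|\px u|^2\le2Y+\frac2{A^2}\int_{\R_-}e^{2x/A}|w|^2\lesssim Y .\qedhere
\]
\end{proof}

\subsection{The liquid side}
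We first compute with a general weight, because a moving weight is needed in Section \ref{s:main}.

\begin{lemma}\label{lem:polarvirial}
Let $\varphi$ be smooth, bounded together with its derivatives, and supported in $[-1,\infty)$. Then
\[
\frac d{dt}\int\varphi\,\eta v=\int\varphi'\big(3(\px a)^2+c^2a^2+v^2\big)+\mathcal R,
\]
where
\begin{equation}\label{Rbound}
|\mathcal R|\le C_f\int\Big[\big(1-H+|a|+|\dot y|\big)|\varphi'|+H'|\varphi|\Big]\ed
+C_f\int|\varphi''\,a\,\px a|+\dot y^2\int H'|\varphi| .
\end{equation}
For $\delta$ small, the constant $C_f$ does not depend on the number $\eps_0$ in \eqref{normal}.
\end{lemma}

\begin{proof}
Assume first that $\varphi$ has compact support. On $(-2,\infty)$ set
\[
Q=\frac{\px^2r}r-f(r^2),\qquad\text{so that}\qquad rQ=\px^2a-M(a).
\]
The distribution $Q$ belongs to $H^{-1}_{\rm loc}$, and below it is only multiplied by functions in $H^1_{\rm loc}$. Mollifying $\Psi$ shows that $\pt b=\im(\pt\Psi/\Psi)$. Hence \eqref{Psi} gives
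\[
\pt v=\px(Q-v^2+\dot yv).
\]
Since $j=r^2v$, the second law in \eqref{laws} reads
\[
\pt j+\px\big((\px r)^2-W(r)-r^2Q+2r^2v^2-\dot yr^2v\big)=0 .
\]
As $\eta v=j-H^2v$, we obtain
\begin{align*}
\frac d{dt}\int\varphi\,\eta v={}&\int\varphi'\big((\px r)^2-W(r)+(2r^2-H^2)v^2-\eta Q-\dot y\eta v\big)\\
&+2\int\varphi HH'(Q-v^2+\dot yv).
\end{align*}
Now use $H'^2=W(H)$, $H''=N(H)$ and $L_+H'=0$ to write
\begin{gather*}
(\px r)^2-W(r)=2(H'\px a-H''a)+(\px a)^2-P(a),\\
HH'Q=\px(H'\px a-H''a)-H'R(a)-H'aQ .
\end{gather*}
The linear terms cancel after an integration by parts. With
\[
\omega=\frac{\varphi'\eta+2\varphi H'a}r=\varphi'\Big(2a-\frac{a^2}r\Big)+2\varphi H'\frac ar,
\]
what remains is
\begin{equation}\label{rightid}
\begin{aligned}
\frac d{dt}\int\varphi\,\eta v={}&\int\varphi'\big((\px a)^2-P(a)+(2r^2-H^2)v^2-\dot y\eta v\big)\\
&+\int\big(\px\omega\,\px a+\omega M(a)\big)-2\int\varphi H'\big(R(a)+Hv^2-\dot yHv\big).
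\end{aligned}
\end{equation}
By \eqref{polar1} and dominated convergence, this identity extends to the weights in the statement.

On the support of $\varphi$ we have $H\ge\frac12$, and $|a|\le\frac14$ for $\delta$ small. With constants independent of $\eps_0$, we then have $|H''|\lesssim H'\lesssim1-H$, $|R(a)|\lesssim a^2$ and
\begin{gather*}
M(a)=\big(c^2+O(1-H+|a|)\big)a,\qquad P(a)=\big(c^2+O(1-H+|a|)\big)a^2,\\
|\px\omega-2\varphi'\px a|\lesssim|\varphi''a|+\big[(|a|+H')|\varphi'|+H'|\varphi|\big](|a|+|\px a|).
\end{gather*}
We insert these bounds in \eqref{rightid} and use $2|\dot yv|\le\dot y^2+v^2$ in its last term. This gives \eqref{Rbound}.
\end{proof}

\begin{lemma}\label{lem:right}
One can fix $\eps_0$, depending only on $f$, so that for $A$ large and $\delta$ small,
\[
\frac d{dt}\cI_+\ge\frac1C\int_{\R_+}e^{-2x/A}\,\ed-C\ell^2 .
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:polarvirial} with $\varphi=\varphi_+$. For $x\ge-1$, \eqref{normal} and the monotonicity of $\chi$ give
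\[
1-H\le\eps_0e^{-c(x+2)/2},\qquad \varphi(x)\le(x+1)e^{2(x+1)/A}\varphi'(x).
\]
Since $A\ge8/c$, it follows that $H'\varphi\le C_f'\eps_0\varphi'$, with $C_f'$ independent of $\eps_0$. Moreover,
\[
|\varphi''|\le\frac2A\varphi'+C(\varphi')^{1/2}\mathbf 1_{[-1,0]},\qquad \int H'\varphi\lesssim1 .
\]
Let $c_*=\min\{1,c^2\}$. By \eqref{orb}, \eqref{polar3} and Young's inequality on $[-1,0]$,
\[
|\mathcal R|\le\Big(C_f(1+C_f')\eps_0+C\delta+\frac CA+\frac{c_*}4\Big)\int\varphi'\ed+C\ell^2 .
\]
Fix $\eps_0$ so that $C_f(1+C_f')\eps_0\le c_*/4$. Then take $A$ large and $\delta$ small, so that $C\delta+C/A\le c_*/4$. The main term in Lemma \ref{lem:polarvirial} is at least $c_*\int\varphi'\ed$, and the result follows.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:virial}}
The bound on $\cI$ follows from \eqref{polar1}. Adding Lemmas \ref{lem:left} and \ref{lem:right}, and using \eqref{polar3} on $\R_+$, we get
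\begin{equation}\label{sum}
\frac d{dt}\cI\ge\frac1C\cD-C\ell^2 .
\end{equation}
Since $u_1$ and $u_2$ each vanish in $(-1,0)$, we have $|u(x)|^2\lesssim(1+|x|)e^{4|x|/A}\cD$. As $A\ge8/\kappa$, this yields, for all $K\ge1$,
\begin{equation}\label{poincare}
\ell^2\lesssim\cD,\qquad \int_{|x|>K}e^{-\kappa|x|}|u|^2\lesssim e^{-\kappa K/4}\,\cD .
\end{equation}
We choose $K$ large, independently of $A$, so that the part $|x|>K$ of $\ell^2$ is absorbed in \eqref{sum}. This proves \eqref{virial}.\qed

\section{Transformed problem and local estimate}\label{s:transformed}

We now control the last term in \eqref{virial}. The constant $K$ is the one from Proposition \ref{prop:virial}.

\begin{proposition}\label{prop:local}
For every $\eps>0$ there exist $B\ge K$ and $C_B>0$ such that, for $\delta$ small enough depending on $\eps$ and for all $T>0$,
\begin{equation}\label{local}
\int_0^T\!\!\int_{-K}^K|u|^2\le2\eps\int_0^T\!\!\int_{-B}^B|\px u|^2+C_B\delta^2 .
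\end{equation}
\end{proposition}

\subsection{Transformed problem}
After a Fourier transform in time, \eqref{system} takes the form
\begin{equation}\label{transformed}
\begin{cases}
i\tau z_1=L_-z_2+\lambda_1H'+g_1,\\
i\tau z_2=-L_+z_1-\lambda_2H+g_2,
\end{cases}
\end{equation}
with $\tau\in\R$ and $\lambda_1,\lambda_2\in\C$. Here $z=(z_1,z_2)$ and $g=(g_1,g_2)$ take values in $\C^2$. The only spectral information that we need is the following statement, proved in Section \ref{s:spectral}.

\begin{proposition}\label{prop:rigid}
Let $\tau\in\R$ and $\lambda_1,\lambda_2\in\C$. Suppose that $z\in H^1_{\rm loc}(\R;\C^2)$ solves \eqref{transformed} on $\R$ with $g=0$, and that $z'\in L^2(\R)$. Then $z_1\in\C H'$ and $z_2\in\C H$.
\end{proposition}

A compactness argument of Ehrling type turns it into an estimate that is uniform in $\tau$.

\begin{lemma}\label{lem:compact}
For every $\eps>0$ there is $B\ge K$ with the following property. Let $z\in H^1(-B,B)$ and $g\in L^2(-B,B)$ satisfy \eqref{transformed} on $(-B,B)$ for some $\tau,\lambda_1,\lambda_2$, and assume that $\int z_1\xi=\int z_2\xi=0$. Then
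\[
\|z\|_{L^2(-K,K)}^2\le\eps\|z'\|_{L^2(-B,B)}^2+B\|g\|_{L^2(-B,B)}^2 .
\]
\end{lemma}

\begin{proof}
Otherwise, for each integer $n\ge K$ there are $z^n,g^n,\tau^n,\lambda^n$ satisfying the hypotheses on $(-n,n)$, with
\[
\|z^n\|_{L^2(-K,K)}=1,\qquad \eps\|(z^n)'\|_{L^2(-n,n)}^2+n\|g^n\|_{L^2(-n,n)}^2<1 .
\]
Along a subsequence, $z^n\to z$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limit is nonzero, is orthogonal to $\xi$, and satisfies $\|z'\|_{L^2(\R)}^2\le1/\eps$.

Test \eqref{transformed} against $\xi$. The terms containing $\tau^n$ vanish, so $\lambda^n$ is bounded, and we may assume that it converges. If $|\tau^n|\to\infty$ along a subsequence, dividing \eqref{transformed} by $\tau^n$ gives $z=0$, which is false. Thus we may also assume that $\tau^n$ converges. Proposition \ref{prop:rigid} now gives $z_1\in\C H'$ and $z_2\in\C H$. Since $\int H'\xi>0$ and $\int H\xi>0$, this forces $z=0$, a contradiction.
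\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Take $B$ from Lemma \ref{lem:compact}. Let $\beta\in C_c^\infty((0,T+2))$ satisfy $0\le\beta\le1$, $\beta=1$ on $[1,T+1]$ and $|\dot\beta|\le2$. By \eqref{system} and \eqref{orb}, the Fourier transforms in time
\[
z_k=\widehat{\beta u_k},\qquad g_k=\widehat{\beta G_k}+\widehat{\dot\beta u_k},\qquad \lambda_1=\widehat{\beta\dot y},\qquad \lambda_2=\widehat{\beta\dot\theta}
\]
satisfy the hypotheses of the lemma for every $\tau$. We integrate in $\tau$ and use Plancherel's identity. Since $\|u(t)\|_{H^1(-B,B)}\le C_B\delta$, the term containing $\dot\beta$ is at most $C_B\delta^2$. Hence
\[
\int_1^{T+1}\!\!\int_{-K}^K|u|^2\le\int_0^{T+2}\!\!\int_{-B}^B\big(\eps|\px u|^2+2B|G|^2\big)+C_B\delta^2 .
\]
By \eqref{R}, \eqref{orb} and Poincar\'e's inequality,
\[
\|G\|_{L^2(-B,B)}\le C_B\delta^\alpha\|\px u\|_{L^2(-B,B)} .
\]
For $\delta$ small, the contribution of $G$ is therefore at most $\eps\int_0^{T+2}\int_{-B}^B|\px u|^2$. The time intervals $(0,1)$ and $(T,T+2)$ contribute at most $C_B\delta^2$. This proves \eqref{local}.\qed

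\section{Proof of Theorem \ref{th:main}}\label{s:main}

\subsection{Local decay}
Set $\eps=(4e^4C_1^2)^{-1}$, take $B$ from Proposition \ref{prop:local}, and fix $A=\max\{A_0,B\}$. Then take $\delta$ small. From now on $A$ and $B$ are constants. Since $\int_{-B}^B|\px u|^2\le e^4\cD$, estimates \eqref{virial} and \eqref{local} give
\[
\int_0^T\cD\,dt\le C\delta^2+C_1^2\int_0^T\!\!\int_{-K}^K|u|^2\le C\delta^2+\frac12\int_0^T\cD\,dt .
\]
Letting $T\to\infty$ and using \eqref{orb} and \eqref{poincare}, we conclude that
\begin{equation}\label{ILED}
\int_0^\infty\big(\cD+\ell^2+\dot y^2+\dot\theta^2\big)dt\lesssim\delta^2 .
\end{equation}
For $\phi\in C_c^\infty(\R)$, the function $t\mapsto\int u(t)\phi$ is square integrable by \eqref{ILED} and has a bounded derivative by \eqref{system}. It therefore tends to zero. As $u(t)$ is bounded in $H^1_{\rm loc}$,
\begin{equation}\label{uconv}
u(t)\to0\quad\text{locally uniformly as }t\to+\infty .
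\end{equation}
By \eqref{orb}, also $\dot y(t)\to0$.

\subsection{Convergence of the phase}
We test the second equation of \eqref{system} against $H'$. Since $L_+H'=0$ and $\int HH'=\frac12$,
\[
\frac d{dt}\Big(\frac\theta2+\int u_2H'\Big)=-\dot y\int u_2H''-\dot\theta\int u_1H'-\int H'\re R(u).
\]
The right side is $O(\ell^2)$ by \eqref{tails}, \eqref{R} and \eqref{orb}, so its integral in time is absolutely convergent and $O(\delta^2)$. The quantity $\int u_2H'$ is $O(\delta)$, and it tends to zero by \eqref{uconv} and dominated convergence. Hence $\theta(t)$ has a limit $\theta_+$, and $\sup_{t\ge0}|\theta(t)|\lesssim\delta$. Together with \eqref{uconv}, this proves \eqref{main:AS}. Moreover,
\[
d\big(e^{i(\theta-\theta_+)}\Psi\big)\lesssim d(\Psi)+|\theta-\theta_+|\lesssim\delta,
\]
and \eqref{main:bound} follows.

\subsection{Convergence in subsonic regions}
Let $0<\nu<c$ and $\nu'=\frac12(\nu+c)$. Suppose that \eqref{main:cone} fails. Then there are $t_n\to\infty$ and $x_n\in[0,\nu t_n]$ with $\inf_n|\eta(t_n,x_n)|>0$. By \eqref{uconv}, $x_n\to\infty$. After passing to a sparse subsequence, the piecewise affine function $X$ with $X(t_n)=x_n$ satisfies $|\dot X|\le\nu'$ on $[t_1,\infty)$.

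For $\Lambda\ge1$ put
\[
\varphi(t,x)=(1-\chi(x))\tanh\frac{x-X(t)}\Lambda,\qquad
\Phi(t,x)=\frac{1-\chi(x)}\Lambda\sech^2\frac{x-X(t)}\Lambda .
\]
Then $\pt\varphi=-\dot X\Phi$. Outside $0\le x\le1$ we have $\px\varphi=\Phi$ and $|\px^2\varphi|\le2\Phi/\Lambda$. We apply Lemma \ref{lem:polarvirial}, adding the term $\int\pt\varphi\,\eta v$. The errors supported in $[0,1]$, and those containing a factor $1-H$ or $H'$, are $O(\cD+\dot y^2)$. Since $|\eta|\le(2+C\delta)|a|$, we find for almost every $t\ge t_1$ that
\[
\frac d{dt}\int\varphi\,\eta v\ge\int\Phi\Big(3(\px a)^2+c^2a^2+v^2-2\nu'|av|-C(\delta+\Lambda^{-1})\ed\Big)-C(\cD+\dot y^2).
\]
Now $c^2a^2+v^2-2\nu'|av|\ge(1-\nu'/c)(c^2a^2+v^2)$. Take $\Lambda$ large and $\delta$ small, depending only on $\nu$ and $f$. The functional $\int\varphi\,\eta v$ is bounded, so \eqref{ILED} gives
\begin{equation}\label{moving}
\int_{t_1}^\infty\!\!\int\Phi\,\eta^2\,dx\,dt<\infty .
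\end{equation}

On the other hand, $\eta(t)$ is bounded in $H^1(\R)$, and $\pt\eta$ is bounded in $H^{-1}(\R)$ by \eqref{laws}. By interpolation and Sobolev embedding, $\eta$ is uniformly continuous in $(t,x)$. Thus $|\eta|$ is bounded below on squares of a fixed size centered at the points $(t_n,x_n)$. For large $n$ the weight $\Phi$ is also bounded below on these squares. This contradicts \eqref{moving} and completes the proof of Theorem \ref{th:main}.\qed

\section{Motion of the kink}\label{s:drift}

In this section we prove Theorem \ref{th:drift}. The sound waves traveling toward the kink are described by
\[
\sigma=\eta-\frac2c\,j .
\]

\begin{lemma}\label{lem:sigma}
In the sense of distributions on $(0,\infty)\times\R$,
\begin{equation}\label{sigma}
\pt\sigma-(c+\dot y)\px\sigma=\dot y\,(H^2)'+\px Z-\frac1c\,\px^3\eta,
\end{equation}
where, uniformly in $t$,
\begin{equation}\label{sigmabound}
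\|Z\|_{L^1(\R)}+\|(\sigma,\eta)\|_{L^2(\R)}+\|(\sigma,\eta)\|_{L^1(\R_-)}\lesssim\delta .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{kink}, $2H'^2+\Pi(H^2)-\frac12(H^2)''=0$. Hence \eqref{laws} gives \eqref{sigma} with
\[
Z=\frac4c\big(2H'\px u_1+|\px u|^2\big)+\frac2c\Big(\Pi(H^2+\eta)-\Pi(H^2)-\frac{c^2}2\eta\Big).
\]
The first term is $O(\delta)$ in $L^1$. On $\R_-$ we have
\[
|\eta|\le2H|u|+|u|^2,\qquad |j|\le H|\px u|+H'|u|+|u||\px u| .
\]
There the second term of $Z$ is $O(|\eta|)$, because $\Pi'(\rho)=\rho f'(\rho)$ is locally bounded on $[0,\infty)$. On $\R_+$ we have $|\eta|\lesssim|a|$ and $|j|\lesssim|v|$. There the second term of $Z$ is $O((1-H)|\eta|+\eta^2)$, because $\Pi'(1)=c^2/2$. Estimate \eqref{sigmabound} now follows from \eqref{tails} and \eqref{polar1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:drift}]
Fix $T\ge1$ and let $\Lambda=T^{2/3}$. For $0\le t\le T$ set
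\[
s(t)=\Lambda+c(T-t)+y(T)-y(t),\qquad \phi(t,x)=\chi\Big(\frac{x-s(t)}\Lambda\Big).
\]
Then $\pt\phi=(c+\dot y)\px\phi$. Since $|\dot y|<c$, we have $s(t)\ge\Lambda$, and therefore $\int(H^2)'\phi=1+O(e^{-c\Lambda})$. The $L^1$ bounds in \eqref{sigmabound} allow us to test \eqref{sigma} against $\phi$. We get
\[
\frac d{dt}\int\sigma\phi=\dot y\int(H^2)'\phi-\int Z\,\px\phi+\frac1c\int\eta\,\px^3\phi=\dot y+O(\delta\Lambda^{-1}).
\]
Integrating over $[0,T]$,
\[
y(T)-y(0)=\int\sigma(T)\phi(T)-\int\sigma(0)\phi(0)+O(\delta T^{1/3}).
\]
The function $\phi(T)$ is supported in $(-\infty,2\Lambda]$, so the first integral is $O(\delta\Lambda^{1/2})$ by \eqref{sigmabound}. By \eqref{ILED}, $|y(T)-y(0)|\lesssim\delta T^{1/2}\lesssim\Lambda$. Thus, on $\R_+$, the function $\phi(0)$ differs from $\mathbf 1_{[0,cT]}$ only on a set of length $O(\Lambda)$. As $\Lambda^{1/2}=T^{1/3}$, we conclude that
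\[
y(T)-y(0)=-\int_0^{cT}\sigma(0,x)\,dx+O(\delta T^{1/3}).
\]
Finally, $y(0)=O(\delta)$, and replacing $\Psi(0)$ by $\psi_0$ in the last integral changes it by $O(\delta)$. This proves \eqref{drift}.

For $\psi_0=H+\eps(1+x^2)^{(\gamma-1)/2}$ with $\frac13<\gamma<\frac12$, we have $\delta=O(|\eps|)$. The integral in \eqref{drift} equals $-\frac{2\eps}\gamma(ct)^\gamma+O(|\eps|)$, which gives the last assertion.
\end{proof}

\section{Spectral theory and positivity}\label{s:spectral}

It remains to prove Proposition \ref{prop:rigid}. This section uses only the properties of $H$ stated at the beginning of Section \ref{s:prelim}.

\subsection{Factorization}
Since $H$ and $H'$ are positive, the operators \eqref{L} have the Darboux factorizations
\[
L_\pm=U_\pm^*U_\pm,\qquad U_+=\px-\frac{H''}{H'},\qquad U_-=\px-\frac{H'}H .
\]
Given $z=(z_1,z_2)$, we introduce
\[
w_1=-H'U_+z_1=H''z_1-H'z_1',\qquad w_2=-HU_-z_2=H'z_2-Hz_2' .
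\]
Then
\begin{equation}\label{cyclic}
\Big(\frac{z_1}{H'}\Big)'=-\frac{w_1}{(H')^2},\qquad w_1'=H'L_+z_1,\qquad
\Big(\frac{z_2}H\Big)'=-\frac{w_2}{H^2},\qquad w_2'=HL_-z_2 .
\end{equation}
If $z'\in L^2(\R)$, then $|z(x)|\le C(1+|x|)^{1/2}$, and \eqref{tails} gives
\begin{equation}\label{wL2}
w_1,w_2\in L^2(\R).
\end{equation}

\subsection{Positivity}
The next lemma excludes, in particular, nonzero embedded eigenvalues.

\begin{lemma}\label{lem:positive}
Let $\tau\in\R\setminus\{0\}$, and let $z$ solve
\begin{equation}\label{eig}
L_+z_1=-\tau z_2,\qquad L_-z_2=-\tau z_1
\end{equation}
on $\R$, with $z'\in L^2(\R)$. Then $z=0$.
\end{lemma}

\begin{proof}
Taking real and imaginary parts, and changing the sign of $z_2$ if necessary, we may assume that $z$ is real and $\tau>0$. Suppose that $z\ne0$. As $x\to+\infty$, the system has the form
\[
z''=\big(\mathsf M+O(e^{-cx})\big)z,\qquad \mathsf M=\begin{pmatrix}c^2&\tau\\ \tau&0\end{pmatrix}.
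\]
The matrix $\mathsf M$ has eigenvalues $k_1^2$ and $-k_2^2$ with $k_1,k_2>0$, and $(k_1^2,\tau)$ is an eigenvector for $k_1^2$.

We apply Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL} to the first order system for $(z,z')$. It states that an integrable perturbation of a constant system with simple eigenvalues $\mu$ and eigenvectors $\mathbf e_\mu$ has a basis of solutions $e^{\mu x}(\mathbf e_\mu+o(1))$ as $x\to+\infty$. Here $\mu\in\{\pm k_1,\pm ik_2\}$. The condition $z'\in L^2(\R_+)$ eliminates first the growing solution and then the two oscillating ones. After multiplying $z$ by a real constant,
\[
z(x)=e^{-k_1x}\big((k_1^2,\tau)+o(1)\big),\qquad z'(x)=O(e^{-k_1x}).
\]
In particular $z_1,z_2>0$ for large $x$, and $w_1,w_2\to0$ at $+\infty$.

Let $(x_0,\infty)$ be the largest half-line on which both $z_1$ and $z_2$ are positive. By \eqref{cyclic} and \eqref{eig}, for $x>x_0$,
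\[
w_1(x)=\tau\int_x^\infty H'z_2>0,\qquad w_2(x)=\tau\int_x^\infty Hz_1>0 .
\]
By \eqref{cyclic} again, $z_1/H'$ and $z_2/H$ are positive and decreasing on $(x_0,\infty)$. Neither of them can vanish at a finite $x_0$, so $x_0=-\infty$. But then $w_2(x)\ge w_2(0)>0$ for all $x\le0$, which contradicts \eqref{wL2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
If $\tau\ne0$, the pair
\[
\Big(z_1-\frac{\lambda_1}{i\tau}H',\ -i\Big(z_2+\frac{\lambda_2}{i\tau}H\Big)\Big)
\]
solves \eqref{eig} and has its derivative in $L^2(\R)$. It vanishes by Lemma \ref{lem:positive}, which is the desired conclusion.

If $\tau=0$, then $L_+z_1=-\lambda_2H$ and $L_-z_2=-\lambda_1H'$. By \eqref{cyclic}, the functions
\[
w_1+\tfrac12\lambda_2H^2\qquad\text{and}\qquad w_2+\tfrac12\lambda_1H^2
\]
are constant. Since $H^2$ has different limits at $-\infty$ and $+\infty$, \eqref{wL2} forces $\lambda_1=\lambda_2=0$ and $w_1=w_2=0$. Hence $z_1/H'$ and $z_2/H$ are constant.\qed

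\begin{thebibliography}{99}

\bibitem{BCDM} J. Bae, S. Cuccagna, D. Del Santo and M. Maeda, \emph{The asymptotic stability of the stable solitons of the generalized good Boussinesq equation}, arXiv:2610.25939.

\bibitem{Ber} J. Berthoumieu, \emph{Asymptotic stability of travelling waves for general nonlinear Schr\"odinger equations with non-zero condition at infinity}, preprint (2025).

\bibitem{BGS} F. B\'ethuel, P. Gravejat and D. Smets, \emph{Asymptotic stability in the energy space for dark solitons of the Gross--Pitaevskii equation}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 1327--1381.

\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of ordinary differential equations}, McGraw-Hill, 1955.

\bibitem{CM} S. Cuccagna and M. Maeda, \emph{The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$}, J. Funct. Anal. \textbf{288} (2025).

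\bibitem{GS} P. Gravejat and D. Smets, \emph{Asymptotic stability of the black soliton for the Gross--Pitaevskii equation}, Proc. Lond. Math. Soc. \textbf{111} (2015), 305--353.

\bibitem{HKP} J. Holmer, P. G. Kevrekidis and D. E. Pelinovsky, \emph{Orbital stability of kinks in the NLS equation with competing nonlinearities}, Proc. Amer. Math. Soc. (2026), arXiv:2512.08840.

\bibitem{HM} J. Holmer and N. Malik, \emph{Direct virial estimates and asymptotic stability of gray solitons}, arXiv:2611.40174.

\bibitem{Kato} T. Kato, \emph{On nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{46} (1987), 113--129.

\bibitem{Kat} G. C. Katsimiga, S. I. Mistakidis, B. A. Malomed, D. J. Frantzeskakis, R. Carretero-Gonz\'alez and P. G. Kevrekidis, \emph{Interactions and dynamics of one-dimensional droplets, bubbles and kinks}, arXiv:2306.07055.

\bibitem{KP} P. G. Kevrekidis and D. E. Pelinovsky, \emph{Persistence of kinks in the NLS equation with competing nonlinearities}, arXiv:2610.02541.

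\bibitem{KMM1} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. \textbf{30} (2017), 769--798.

\bibitem{KMM2} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. \textbf{24} (2022), 2133--2167.

\bibitem{KMMV} M. Kowalczyk, Y. Martel, C. Mu\~noz and H. Van Den Bosch, \emph{A sufficient condition for asymptotic stability of kinks in general $(1+1)$-scalar field models}, Ann. PDE \textbf{7} (2021), Paper 10.

\bibitem{LLT} S. Le Coz, D. Li and T.-P. Tsai, \emph{Fast-moving finite and infinite trains of solitons for nonlinear Schr\"odinger equations}, arXiv:1304.3049.

\bibitem{LT} S. Le Coz and T.-P. Tsai, \emph{Infinite soliton and kink-soliton trains for nonlinear Schr\"odinger equations}, arXiv:1309.7846.

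\bibitem{LN} W. Leighton and Z. Nehari, \emph{On the oscillation of solutions of self-adjoint linear differential equations of the fourth order}, Trans. Amer. Math. Soc. \textbf{89} (1958), 325--377.

\bibitem{Martel} Y. Martel, \emph{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode}, Probab. Math. Phys. \textbf{3} (2022), 839--867.

\bibitem{MaMe} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the subcritical gKdV equations revisited}, Nonlinearity \textbf{18} (2005), 55--80.

\bibitem{MaMu} C. Maul\'en and C. Mu\~noz, \emph{Asymptotic stability of the fourth order $\phi^4$ kink for general perturbations in the energy space}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire, doi:10.4171/aihpc/112.

\bibitem{Mis} S. I. Mistakidis et al., \emph{Generic transverse stability of kink structures in atomic and optical nonlinear media with competing attractive and repulsive interactions}, Phys. Rev. Lett. \textbf{134} (2025), arXiv:2405.19607.

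\bibitem{PA} D. S. Petrov and G. E. Astrakharchik, \emph{Ultradilute low-dimensional liquids}, Phys. Rev. Lett. \textbf{117} (2016), 100401.

\bibitem{Zhi} P. E. Zhidkov, \emph{Korteweg--de Vries and nonlinear Schr\"odinger equations: qualitative theory}, Lecture Notes in Math. 1756, Springer, 2001.

\end{thebibliography}

\end{document}
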